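\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Sym}[1]{\mathbb{S}^{#1}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
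\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lin}{span}

\title[Semidefinite Integrality at a Nearly Linear Scale]{Semidefinite
Integrality at a Nearly Linear Scale\\ and the Conway--Sloane Problem on
Integral Coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the semidefinite theory of total dual integrality, a slack matrix counts
as integral when it is a sum of rank-one matrices built from integer
vectors. A positive semidefinite matrix $S$ with integer entries need not be
such a sum, although some multiple $sS$ always is. In 1989, Conway and
Sloane introduced the least order $\varphi(s)$ of a matrix for which the
multiplier $s$ fails. They showed that $\varphi(s)=O(s)$, and the best
published lower bound is of order $(\log s)^2$.

We prove that $\varphi(s)=s^{1+o(1)}$. More precisely, if $n$ is large, $S$
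has order $n$, and $s\ge n(\log n)^{12}$ is an integer, then $sS$ is a sum
of at most $n(\log n)^4$ matrices $vv^{\tp}$ with $v\in\Z^n$. Equivalently,
every integral lattice of rank $n$ has integral coordinates at every such
scale. The proof shows that almost all lattice matrices are sums of this
kind with respect to Wishart weights, and then mixes these weights into one
that is nearly invariant under a reflection.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A nonnegative vector with integer entries is a sum of unit vectors. This is
why an integral dual solution of a linear program can be read as a family
of combinatorial objects. For semidefinite programs, de Carli Silva and
Tun\c{c}el~\cite{CT} showed that a rank constraint on the dual slack cannot
play this role. Their idea was to ask instead that the slack be a
\emph{sum} of rank-one matrices $vv^{\tp}$, where each $v$ is a lifted
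incidence vector. We keep this additive notion of integrality and allow all
integer vectors: call a symmetric $n\times n$ matrix \emph{decomposable} if
it equals $\sum_{i=1}^m v_iv_i^{\tp}$ for some $v_1,\dots,v_m\in\Z^n$. In
small orders this is the same as being positive semidefinite with integer
entries:

\begin{theorem}[Mordell and Ko; see~\cite{CS}]
\label{thm:mordell}
Every positive semidefinite integer matrix of order at most $5$ is
decomposable. The Gram matrix of the root lattice $E_6$ is not.
\end{theorem}

The two notions agree again after scaling. A positive semidefinite integer
matrix $S$ has a rational $LDL^{\tp}$ factorization, so $sS$ is
decomposable for some positive integer $s$. Conway and Sloane~\cite{CS}
studied how large $s$ has to be. If $S$ is a Gram matrix of an integral
lattice $L$, then $sS$ is decomposable exactly when $\sqrt{s}\,L$ is
isometric to a sublattice of some $\Z^m$. In this case they call $L$
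\emph{$s$-integrable}, and they define
\[
  \varphi(s)\coloneqq\min\{\,n:\text{some integral lattice of rank $n$ is
  not $s$-integrable}\,\}.
\]
Theorem~\ref{thm:mordell} says that $\varphi(1)=6$. Conway and Sloane
proved that $\varphi(2)=12$ and $\varphi(3)=14$. For large $s$ they gave a
linear upper bound and a lower bound of order
$\log\log s/\log\log\log s$. The lower bound was improved by Kim and
Oh~\cite{KO1,KO2}, and then by Beli, Chan, Icaza, and Liu~\cite{BCIL}, who
used a balanced form of Hermite--Korkin--Zolotarev reduction. To our
knowledge, the best published bounds are the following.

\begin{theorem}[\cite{CS,BCIL}]
\label{thm:known}
There is $c>0$ such that
$c(\log s)^2\le\varphi(s)\le(2\pi e+o(1))\,s$ as $s\to\infty$.
\end{theorem}

So the scale needed in rank $n$ was known only to lie between $\Omega(n)$
and $e^{O(\sqrt n)}$. We show that the linear bound is correct up to a
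power of the logarithm.

\begin{theorem}
\label{thm:main}
There is $n_0$ such that the following holds for all $n\ge n_0$. If $S$ is
a positive semidefinite integer matrix of order $n$ and
$s\ge n(\log n)^{12}$ is an integer, then
\[
  sS=\sum_{i=1}^m v_iv_i^{\tp}
  \qquad\text{for some }v_1,\dots,v_m\in\Z^n\text{ with }m\le n(\log n)^4.
\]
\end{theorem}

\begin{corollary}
\label{cor:main}
For all large $s$,
\[
  \frac{s}{(\log s)^{12}}<\varphi(s)\le(2\pi e+o(1))\,s.
\]
In particular, $\varphi(s)=s^{1+o(1)}$.
\end{corollary}

\noindent(Apply Theorem~\ref{thm:main} with
$n=\lfloor s/(\log s)^{12}\rfloor$, padding smaller matrices with zeros.
We have not optimized the exponent $12$, and we do not decide whether the
logarithmic factor can be removed.)

We share with~\cite{CT} the view of integrality as membership in a
semigroup. In our setting, to show that a given matrix is integral, it suffices to split it
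into two integral matrices, and these may be chosen generically. The
analytic tools come from elsewhere. The proof has four steps:
\begin{enumerate}[(i)]
\item reduce to decomposing $sI$ over a unimodular lattice;
\item bound the theta series of the lattice pointwise, with losses that are
  only polylogarithmic per dimension;
\item deduce that almost all lattice matrices $T$ are decomposable, for
  each weight in a family of Wishart weights;
\item mix these weights into one that is nearly invariant under
  $T\mapsto sI-T$.
\end{enumerate}

Two difficulties shape this plan. First, we cannot afford to lose a power
of $n$ in the scale, which rules out the usual estimates for reduced bases.
Step~(ii) uses the reverse Minkowski theorem of Regev and
Stephens-Davidowitz~\cite{RS} in their place. Second, a Wishart law with
$N$ degrees of freedom is close to a Gaussian law only when $N$ is much
larger than $n^3$~\cite{BDER}, whereas our $N$ is nearly linear in $n$. In
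this range the law is skewed, so the reflection of a typical matrix is not
typical. Step~(iv) cancels the skew.

Several earlier works are related to ours. The semigroup of decomposable
matrices is studied from the side of optimization in~\cite{DMXZ,DS}. The
circle method has long been applied to representations of one quadratic
form by another, with the dimensions held fixed; see~\cite{Ki,DH}. Versions
in growing dimension appear in combinatorial existence proofs~\cite{dLL,KLP}.
Weyl differencing, the majorization of theta series by terms of Eisenstein
series, and the passage from ``almost all'' to ``all'' by adding two
summands are classical devices. The sublattice used in step~(ii) is a term
of the canonical filtration of Stuhler and Grayson~\cite{Gr}.

\begin{table}[!ht]
\caption{Notation for a lattice $\Lambda$. The matrices act on
$\lin\Lambda$.}
\label{tbl:lattice}
\centering
\renewcommand{\arraystretch}{1.2}
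\begin{tabular}{r c p{11.5cm}}
\toprule
$\det\Lambda$ & $\coloneqq$ & the covolume of $\Lambda$ in its span, with
  $\det\{0\}=1$\\
$\Lambda^*$ & $\coloneqq$ & the dual lattice, taken in $\lin\Lambda$\\
$\Lambda/W$ & $\coloneqq$ & the projection of $\Lambda$ orthogonally to a
  primitive sublattice $W$\\
$W^\perp$ & $\coloneqq$ & $(\Lambda/W)^*\subseteq\Lambda^*$, so that
  $\det W^\perp=\det W/\det\Lambda$\\
$\rho(\Lambda)$ & $\coloneqq$ & $\sum_{v\in\Lambda}e^{-\pi|v|^2}$\\
$\Sc_N(\Lambda)$ & $\coloneqq$ &
  $\{\sum_{i=1}^Nv_iv_i^{\tp}:v_1,\dots,v_N\in\Lambda\}$\\
$\Lc(\Lambda)$ & $\coloneqq$ & the group generated by
  $\{vv^{\tp}:v\in\Lambda\}$\\
$\Ic(\Lambda)$ & $\coloneqq$ & the symmetric $X$ with $u^{\tp}Xv\in\Z$ for
  all $u,v\in\Lambda$\\
$\Ec(\Lambda)$ & $\coloneqq$ & the symmetric $X$ with $v^{\tp}Xv\in2\Z$ for
  all $v\in\Lambda$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Notation}

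Notation for lattices is collected in Table~\ref{tbl:lattice}. A sublattice
$W$ of $\Lambda$ is \emph{primitive} if $W=\Lambda\cap\lin W$. A lattice
$L$ is \emph{integral} if $L\subseteq L^*$, and \emph{unimodular} if
$L=L^*$.

The space $\Sym{n}$ of real symmetric matrices carries the operator norm
$\|\cdot\|$ and the measure $dX=\prod_{i\le j}dX_{ij}$. We put
\[
  \Uc\coloneqq\{X\in\Sym{n}:\|X\|\le1\},\qquad
  \Delta(X)\coloneqq|\det(I-\ii X)|=\det(I+X^2)^{1/2}.
\]
We write $\det_+T$ for $\det T$ if $T$ is positive definite, and for $0$
otherwise. If the columns of $C$ form a basis of a lattice
$\Lambda\subseteq\R^n$ of rank $n$, then $\Lc(\Lambda)$ consists of the
matrices $CGC^{\tp}$ with $G$ symmetric and integer. Since
$G\mapsto CGC^{\tp}$ has Jacobian $|\det C|^{n+1}$,
\begin{equation}
\label{eq:covol}
  \Lc(\Lambda),\ \Ic(\Lambda),\ \Ec(\Lambda)\quad\text{have covolumes}\quad
  D,\ D^{-1},\ 2^nD^{-1},\qquad\text{where }D\coloneqq(\det\Lambda)^{n+1}.
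\end{equation}
Logarithms are natural. Throughout, $n$ is large, implied constants are
absolute, and $o(1)$ refers to $n\to\infty$, uniformly in all other data.

\subsection{Organization}

Section~\ref{sec:framework} reduces the problem to unimodular lattices and
gathers the tools. Section~\ref{sec:theta} bounds the theta series, and
Section~\ref{sec:almost} proves that almost all lattice matrices are
decomposable. Section~\ref{sec:symm} symmetrizes the weights and completes
the proof. Open problems are listed in Section~\ref{sec:conclusion}, and
some elementary matrix integrals are estimated in
Appendix~\ref{sec:integrals}.

\section{Lattice Framework and Basic Tools}
\label{sec:framework}

\subsection{Reduction to Unimodular Lattices}

The next lemma is known, even with rank $n+3$~\cite{CS}. We give the short
proof by Zarhin's four-squares trick.

\begin{lemma}
\label{lem:embed}
Every integral lattice $L$ of rank $n$ is isometric to a sublattice of a
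unimodular lattice of rank $8n$.
\end{lemma}

\begin{proof}
Let $d\coloneqq[L^*:L]=(\det L)^2$. Write $d-1$ as a sum of four squares.
Quaternion multiplication then gives $Q\in\Z^{4\times4}$ with
$Q^{\tp}Q=(d-1)I$, which acts on $(L^*)^4$. Put
\[
  L'\coloneqq\{(x,y)\in(L^*)^4\times(L^*)^4:y-Qx\in L^4\}.
\]
The inner product of $(x,y),(x',y')\in L'$ is congruent modulo $1$ to
$d\ip{x}{x'}$, which is an integer. Moreover, $L'$ contains $L^8$ with
index $d^4=\det(L^8)$. So $L'$ is integral and $\det L'=1$.
\end{proof}

We shall prove Theorem~\ref{thm:main} in the following form.

\begin{theorem}
\label{thm:unimodular}
There is a constant $C$ such that, for all large $n$, every unimodular
lattice $L\subseteq\R^n$ of rank $n$, and every integer
$s\ge Cn(\log n)^{11}(\log\log n)^3$, we have $sI\in\Sc_m(L)$ for some
$m\le Cn(\log n)^3(\log\log n)^3$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from
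Theorem~\ref{thm:unimodular}]
The form $S$ makes $\Z^n/(\Z^n\cap\ker S)$ an integral lattice. Add copies
of $\Z$ to reach rank $n$ and apply Lemma~\ref{lem:embed}. This gives
$S_{jl}=\ip{x_j}{x_l}$ for vectors $x_1,\dots,x_n$ in a unimodular lattice
$L$ of rank $8n$. For large $n$, Theorem~\ref{thm:unimodular} gives
$sI=\sum_{i=1}^mu_iu_i^{\tp}$ with $u_i\in L$ and $m\le n(\log n)^4$. Take
$v_i\coloneqq(\ip{u_i}{x_j})_{j=1}^n\in\Z^n$.
\end{proof}

This form of the problem also explains the upper bound in
Theorem~\ref{thm:known}. If $sI=\sum_iu_iu_i^{\tp}$, then $|u_i|^2\le s$
for each $i$. By the Conway--Thompson theorem, there are unimodular
lattices of rank $n$ whose nonzero vectors all have squared length at least
$(1-o(1))n/(2\pi e)$; see~\cite{CS}.

\subsection{Sparse Lattices}

\begin{definition}
For $u>0$, a lattice $\Gamma$ is \emph{$u$-sparse} if
$\det\Gamma'\ge u^{\rank\Gamma'}$ for every sublattice $\Gamma'$ of
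$\Gamma$.
\end{definition}

Integral lattices are $1$-sparse, because their Gram determinants are
positive integers. The one deep result that we use is the following.

\begin{theorem}[Regev and Stephens-Davidowitz~{\cite[Theorem~1.2]{RS}}]
\label{thm:RM}
If $\Gamma$ is a $1$-sparse lattice of rank $m\ge1$ and
$t\ge10(\log m+2)$, then $\rho(t\Gamma)\le3/2$.
\end{theorem}

From now on we fix
\[
  t\coloneqq10(\log(2n)+2),\qquad\kappa\coloneqq27t^4.
\]

\begin{lemma}
\label{lem:mass}
Let $\Gamma$ be a lattice of rank $m\le2n$.
\begin{enumerate}[(i)]
\item If $\Gamma$ is $u$-sparse and $u\ge2t$, then
  $\rho(\Gamma)\le1+e^{-2u^2}$.
\item If $\Gamma$ is $u$-sparse and $u\le t$, then
  $\rho(\Gamma)\le\frac32(t/u)^m$.
\item If $\Gamma'$ is a primitive sublattice, then
  $\rho(\Gamma)\le\rho(\Gamma')\rho(\Gamma/\Gamma')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), each nonzero $x\in\Gamma/u$ has $|x|\ge1$, so
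$e^{-\pi u^2|x|^2}\le e^{-\pi(u^2-t^2)}e^{-\pi t^2|x|^2}$. Sum over $x$ and
apply Theorem~\ref{thm:RM}. For (ii), Poisson summation gives
$\rho(\Gamma)\le c^m\rho(c\Gamma)$ for $c\ge1$; take $c=t/u$. For (iii),
Poisson summation shows that no translate of $\Gamma'$ within its span has
larger Gaussian mass than $\Gamma'$; sum over the cosets of $\Gamma'$.
\end{proof}

\begin{lemma}
\label{lem:count}
Let $\Gamma$ be a $u$-sparse lattice of rank $n$, let $1\le r\le n$, and
let $\nu\ge n+1$. Then
\[
  \sum_{\Gamma'}(\det\Gamma')^{-\nu}\le u^{-r\nu}n^{nr},
\]
where $\Gamma'$ ranges over the primitive sublattices of rank $r$.
\end{lemma}

\begin{proof}
By scaling we may take $u=1$, and then we may take $\nu=n+1$. By
Minkowski's second theorem, $\Gamma'$ contains independent vectors
$x_1,\dots,x_r$ with $\prod_i|x_i|\le r^{r/2}\det\Gamma'$, and they
determine $\Gamma'$. A packing argument shows that $\Gamma$ has at most
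$(3R)^n$ vectors of length at most $R$ when $R\ge1$. Hence
$\sum_{x\in\Gamma\setminus\{0\}}|x|^{-n-1}\le(n+1)3^n$. The sum is
therefore at most $\bigl(n^{(n+1)/2}(n+1)3^n\bigr)^r\le n^{nr}$.
\end{proof}

\subsection{Matrix Integrals}

For real $b>(n-1)/2$, the \emph{Wishart law of shape $b$} is the
probability law on $\Sym{n}$ with density proportional to
$(\det H)^{b-(n+1)/2}e^{-\tr H}$ on the positive definite cone. It
satisfies
\begin{equation}
\label{eq:wishart}
  \Ex\,e^{-\tr(ZH)}=\det(I+Z)^{-b}
\end{equation}
for every complex symmetric $Z$ such that $I+\operatorname{Re}Z$ is
positive definite~\cite[Theorem~2.1.11]{Mu}. Here and below, powers of
determinants use the continuous branch that equals $1$ at the identity.

We fix an integer $N$ with
\begin{equation}
\label{eq:N}
  n(\log n)^2\le N\le n^2.
\end{equation}
Thus $n^{O(n)}=e^{o(N)}$, which we use without further comment. Put
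$J_l\coloneqq\int_{\Sym{l}}\Delta(X)^{-N}dX$ and $J_0\coloneqq1$. The next
lemma is proved in Appendix~\ref{sec:integrals}.

\begin{lemma}
\label{lem:integrals}
Let $1\le l\le n$. Then
\begin{enumerate}[(i)]
\item $\int_{\Sym{l}}\Delta(X)^{-2n}dX\le e^{O(l^2)}$;
\item $J_{l-1}\le N^nJ_l$;
\item $\int_{\Sym{n}\setminus\Uc}\Delta(X)^{-N}dX\le(3/4)^NJ_n$.
\end{enumerate}
\end{lemma}

\section{Bounds for the Theta Series}
\label{sec:theta}

In this section and the next, $\Lambda\subseteq\R^n$ is a lattice of rank
$n$ such that, for some real $\sigma$,
\begin{equation}
\label{eq:hyp}
  \sigma\ge4\kappa,\qquad\Lambda^*\text{ is $\sigma$-sparse},\qquad
  \det\Lambda^*\le(2\sigma)^n.
\end{equation}
We drop $\Lambda$ from $\Lc,\Ic,\Ec,\Sc_N$, and define
\[
  \psi(X)\coloneqq\det\Lambda\sum_{v\in\Lambda}
     e^{-\pi|v|^2+\pi\ii v^{\tp}Xv},\qquad
  \psi_0(X)\coloneqq\det(I-\ii X)^{-1/2}.
\]
The function $\psi$ lives on the torus $\T\coloneqq\Sym{n}/\Ec$.
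By~\eqref{eq:covol}, the Haar probability measure on $\T$ is
$d\mu=2^{-n}D\,dX$. Errors will be compared with
\[
  \mathfrak m\coloneqq2^{-n}DJ_n=2^{-n}D\int_{\Sym{n}}|\psi_0(X)|^{2N}dX.
\]
We first deal with the matrices near $\Ic$.

\begin{lemma}
\label{lem:major}
Let $X\in\Uc$. Then $|\psi(X)/\psi_0(X)-1|\le e^{-\sigma^2}$. If
$E\in\Ic\setminus\Ec$, then
$|\psi(X+E)|\le e^{-\sigma^2/4}|\psi_0(X)|$.
\end{lemma}

\begin{proof}
For $E\in\Ic$, the map $v\mapsto v^{\tp}Ev\bmod2$ is additive on $\Lambda$.
So it equals $v\mapsto\ip{w}{v}\bmod2$ for some $w\in\Lambda^*$, and
$w\in2\Lambda^*$ exactly when $E\in\Ec$. Poisson summation gives
\[
  \psi(X+E)=\psi_0(X)\sum_{z\in\Lambda^*+w/2}
    e^{-\pi z^{\tp}(I-\ii X)^{-1}z}.
\]
The real part of $(I-\ii X)^{-1}$ is $(I+X^2)^{-1}\succeq I/2$. The two
claims follow from Lemma~\ref{lem:mass}(i), applied to $\Lambda^*/\sqrt2$
and to $\Lambda^*/(2\sqrt2)$.
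\end{proof}

Let $W$ be a primitive sublattice of $\Lambda$. Write $X_W$ for the
compression of $X\in\Sym{n}$ to $\lin W$. A symmetric operator $Q$ on
$\lin W$ is \emph{rational} if $u^{\tp}Qv\in\Q$ for all $u,v\in W$. Its
\emph{height} is
\[
  h(Q)\coloneqq\bigl[\,W:\{v\in W:Qv\in W^*\}\,\bigr].
\]
The height depends only on $Q$ modulo $\Ic(W)$, and it equals $1$ exactly
when $Q\in\Ic(W)$.

The next bound is the main estimate. Its loss $\kappa^r$ depends only on
the \emph{corank} $r$ of $W$, so it is outweighed by
$\det W^\perp\ge\sigma^r$.

\begin{proposition}
\label{prop:pointwise}
For each $X\in\Sym{n}$ there exist a primitive sublattice $W$ of $\Lambda$,
of some rank $n-r$, and a rational symmetric operator $Q$ on $\lin W$ such
that
\begin{equation}
\label{eq:pointwise}
  |\psi(X)|^2\le
  \frac{1.1\,\kappa^r}{h(Q)\,\det(W^\perp)\,\Delta(X_W-Q)}.
\end{equation}
\end{proposition}

\begin{proof}
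Expand $|\psi(X)|^2$ as a sum over pairs $v,v'\in\Lambda$, and put $d=v-v'$
and $u=(v+v')/2$. Poisson summation in $u$ and the triangle inequality give
\begin{equation}
\label{eq:weyl}
  |\psi(X)|^2=(\det\Lambda)^2\sum_{d\in\Lambda}e^{-\pi|d|^2/2}
  \sum_{u\in\Lambda+d/2}e^{-2\pi|u|^2+2\pi\ii\ip{Xd}{u}}
  \le2^{-n/2}\det\Lambda\cdot\rho(\Gamma/\sqrt2),
\end{equation}
where
\[
  \Gamma\coloneqq\{(d,Xd-z):d\in\Lambda,\ z\in\Lambda^*\}\subseteq\R^{2n}.
\]
Let $\omega((x,y),(x',y'))\coloneqq\ip{x}{y'}-\ip{y}{x'}$, and let $\Phi$
be the orthogonal matrix of this form. On $\Gamma$ the form takes the values
$\ip{z}{d'}-\ip{d}{z'}$, so it is a perfect integer pairing. In other
words, $\Gamma^*=\Phi\Gamma$.

Put $\tau\coloneqq1/(3t)$. Choose a sublattice $M$ of $\Gamma$, possibly
zero, that minimizes $\det(M)/\tau^{\rank M}$. It exists because only
finitely many sublattices have determinant below a given bound, and it is
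primitive. Let $m\coloneqq\rank M$. Comparing $M$ with its primitive
sublattices $M'$ gives
\begin{equation}
\label{eq:quot}
  \det(M/M')\le\tau^{\rank(M/M')}.
\end{equation}
The primitive sublattices of $M^*$ are the duals of these quotients, so
$M^*$ is $3t$-sparse. Comparing $M$ with the sublattices that contain it
shows that $\Gamma/M$ is $\tau$-sparse.

We claim that
\begin{equation}
\label{eq:isotropic}
  M\subseteq M^\omega\coloneqq\{\gamma\in\Gamma:\omega(\gamma,M)=0\}.
\end{equation}
Let $M'\coloneqq M\cap M^\omega$. The restriction of $\omega$ to $M/M'$ is
integer valued and nondegenerate, so its determinant in a basis of $M/M'$
is at least $1$ in absolute value. Since $\|\Phi\|=1$, this absolute value
is at most $\det(M/M')^2$. By~\eqref{eq:quot} we get $M'=M$, which
proves~\eqref{eq:isotropic}.

Now apply Lemma~\ref{lem:mass}(iii) to the chain
$M\subseteq M^\omega\subseteq\Gamma$, scaled by $1/\sqrt2$. For the first
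factor, Poisson summation and Lemma~\ref{lem:mass}(i) give
\[
  \rho(M/\sqrt2)=\frac{2^{m/2}\rho(\sqrt2M^*)}{\det M}
  \le(1+o(1))\frac{2^{n/2}}{\det M}.
\]
The lattice $M^\omega/M$ is $\tau$-sparse of rank $2(n-m)$. Its factor is
$1$ if $m=n$. Otherwise it is at most
$\frac32(18t^4)^{n-m}\le\kappa^{n-m}$ by Lemma~\ref{lem:mass}(ii). Finally,
$\Gamma/M^\omega$ is the projection of $\Gamma=\Phi\Gamma^*$ onto
$\Phi(\lin M)$, that is, it equals $\Phi M^*$. Its factor is $1+o(1)$ by
Lemma~\ref{lem:mass}(i), as $3t/\sqrt2\ge2t$. With~\eqref{eq:weyl} we
obtain
\begin{equation}
\label{eq:detM}
  |\psi(X)|^2\le1.1\,\kappa^{n-m}\,\frac{\det\Lambda}{\det M}.
\end{equation}

It remains to bound $\det M$ from below. Let $M_1\subseteq\Lambda$ be the
projection of $M$ to the first $n$ coordinates, and let
$M_0\subseteq\{0\}\times\Lambda^*$ be the kernel of this projection. Put
$W\coloneqq\Lambda\cap\lin M_1$ and $r\coloneqq n-\rank W$, so that
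$r\ge n-m$. Let $\Pi$ be the orthogonal projection of $\R^n$ onto $\lin W$.
By~\eqref{eq:isotropic},
\[
  \ip{z}{d'}=\ip{d}{z'}\qquad
  \text{whenever }(d,Xd-z),(d',Xd'-z')\in M.
\]
Hence $\Pi z=0$ when $d=0$, and $Qd\coloneqq\Pi z$ defines a symmetric
operator on $\lin W$. It maps $M_1$ into $W^*$. So $Q$ is rational and
$h(Q)\le[W:M_1]$.

The orthogonal projection $(x,y)\mapsto(x,\Pi y)$ kills $M_0$ and maps $M$
onto $\{(d,(X_W-Q)d):d\in M_1\}$. Therefore
\[
  \det M=\det M_0\cdot\det(M/M_0)
  \ge\det M_0\cdot\det M_1\cdot\Delta(X_W-Q)
  \ge h(Q)\det W\cdot\Delta(X_W-Q),
\]
where we used $\det M_0\ge1$. Substitute this in~\eqref{eq:detM}.
\end{proof}

\begin{corollary}
\label{cor:minor}
We have $\int_{\T\setminus\Uc}|\psi|^{2N}d\mu=o(\mathfrak m)$, where $\Uc$
is identified with its image in $\T$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:major}, the $2^n-1$ translates $E+\Uc$ with
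$E\in\Ic/\Ec$ nonzero contribute at most
$2^ne^{-\sigma^2N/2}\mathfrak m$. For $X\notin\Ic+\Uc$, we bound
$|\psi(X)|^{2N}$ by the sum over all pairs $(W,Q)$ of the $N$th power of
the right side of~\eqref{eq:pointwise}.

Fix $W$ of rank $l=n-r$. A class of height $h$ modulo $\Ic(W)$ is
determined by a homomorphism $\Z^l\to(\Q/\Z)^l$ whose image has order $h$.
The possible images correspond to the sublattices of index $h$ in $\Z^l$,
of which there are at most $h^{2l}$ by the Hermite normal form. So there
are at most $h^{3n}$ such classes, and
\begin{equation}
\label{eq:heights}
  \sum_{Q\bmod\Ic(W),\ h(Q)\ge2}h(Q)^{-N}\le2^{-N/2}.
\end{equation}
The map $X\mapsto X_W$ induces a surjective homomorphism from $\T$ to the
torus of symmetric operators on $\lin W$ modulo $\Ic(W)$, so it preserves
Haar probability measure. Unfolding with~\eqref{eq:covol} gives, for each
rational $Q_0$,
\begin{equation}
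\label{eq:unfold}
  \int_\T\ \sum_{Q\in Q_0+\Ic(W)}\Delta(X_W-Q)^{-N}d\mu(X)
  =(\det W)^{l+1}J_l.
\end{equation}

Suppose first that $r=0$, so $W=\Lambda$. By~\eqref{eq:heights}
and~\eqref{eq:unfold}, the terms with $h(Q)\ge2$ contribute at most
$1.1^N2^{-N/2}DJ_n$. If $h(Q)=1$, then $Q\in\Ic$ and so $X-Q\notin\Uc$. By
Lemma~\ref{lem:integrals}(iii), these terms contribute at most
$1.1^N(3/4)^NDJ_n$.

Now fix $r\ge1$. By~\eqref{eq:hyp},
\[
  (\det W)^{l+1}=D(\det\Lambda^*)^r(\det W^\perp)^{l+1}
  \le D(2\sigma)^{nr}(\det W^\perp)^{l+1}.
\]
Also $J_l\le N^{nr}J_n$ by Lemma~\ref{lem:integrals}(ii). The lattices
$W^\perp$ are the primitive sublattices of rank $r$ in $\Lambda^*$. By
Lemma~\ref{lem:count}, the terms of corank $r$ contribute at most
\[
  2\cdot1.1^N\kappa^{rN}(2\sigma N)^{nr}DJ_n
    \sum_W(\det W^\perp)^{-(N-l-1)}
  \le2\cdot1.1^NDJ_n\Bigl(\kappa^N\sigma^{-(N-2n)}(2nN)^n\Bigr)^r.
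\]
Since $\sigma\ge4\kappa$, the quantity in parentheses is at most
$4^{-N}n^{O(n)}\le2^{-N}$.

The sum of the contributions of all $r\ge0$ is $O(0.9^N)DJ_n$, which is
$o(\mathfrak m)$.
\end{proof}

\section{Integrality for Almost All Matrices}
\label{sec:almost}

We shall compare the number of decompositions of $T\in\Lc$ with a Wishart
density evaluated at $T$. The next lemma controls the effect of restricting
that density to $\Lc$.

\begin{lemma}
\label{lem:alias}
The following hold.
\begin{enumerate}[(i)]
\item Every nonzero $E\in\Ic$ has $\|E\|\ge\sigma^2$.
\item $\sum_{E\in\Ic\setminus\{0\}}3^{N\rank E}\Delta(E)^{-N/2}=o(1)$.
\item If $X\in\Uc$ and $E\in\Sym{n}$, then
  $\Delta(X+E)\ge9^{-\rank E}\Delta(X)\Delta(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E\in\Ic$ have rank $r\ge1$. Its range is spanned by a primitive
sublattice $\Gamma$ of $\Lambda^*$. Let the columns of $C$ be a basis of
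$\Gamma$, and write $E=CGC^{\tp}$. Since $C^{\tp}\Lambda=\Z^r$ and
$E\Lambda\subseteq\Gamma$, the nonsingular matrix $G$ has integer entries.
So the product of the nonzero singular values of $E$ is at least
$(\det\Gamma)^2\ge\sigma^{2r}$. This proves~(i), and it shows that
\begin{equation}
\label{eq:DeltaE}
  \Delta(E)\ge(\det\Gamma)^2.
\end{equation}

For (ii), fix $\Gamma$ and regard the matrices $E\in\Ic$ with range
$\lin\Gamma$ as elements of $\Sym{r}$. By~(i), the unit balls centered at
them are disjoint. Each ball has volume at least
$(2/r)^{r(r+1)/2}\ge n^{-nr}$. If $Y\in\Sym{r}$ and $\|Y\|\le1$, then
$\Delta(E+Y)\le2^r\Delta(E)$, because $\|(I-\ii E)^{-1}\|\le1$. So
Lemma~\ref{lem:integrals}(i) gives $\sum_E\Delta(E)^{-2n}\le n^{O(nr)}$ for
these $E$. By~\eqref{eq:DeltaE} and Lemma~\ref{lem:count}, the sum in~(ii)
is at most
\[
  \sum_{r=1}^n3^{rN}n^{O(nr)}\sum_{\rank\Gamma=r}(\det\Gamma)^{-(N-4n)}
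  \le\sum_{r=1}^n\Bigl(3^N\sigma^{-(N-4n)}n^{O(n)}\Bigr)^r=o(1).
\]

For (iii), write matrices in blocks with respect to the range and the
kernel of $E$, so that $E=E_1\oplus0$ with $E_1$ of order $r$. Put
\[
  F\coloneqq I-\ii X_{11}+X_{12}(I-\ii X_{22})^{-1}X_{21}.
\]
Taking Schur complements gives
$\Delta(X+E)/\Delta(X)=|\det(F-\ii E_1)|/|\det F|$. We have $\|F-I\|\le2$,
so $|\det F|\le3^r$. The Hermitian part of $F-\ii E_1$ is at least $I$, so
$|(F-\ii E_1)x|\ge|x|$ for every complex vector $x$. It follows that
$|(I-\ii E_1)x|\le3|(F-\ii E_1)x|$, and hence
$\Delta(E)\le3^r|\det(F-\ii E_1)|$.
\end{proof}

\begin{theorem}
\label{thm:almost}
Assume~\eqref{eq:N} and~\eqref{eq:hyp}. Put $a\coloneqq N-n-1$ and
$p(T)\coloneqq(\det_+T)^ae^{-2\pi\tr T}$. Then
\[
  \sum_{T\in\Lc}p(T)=\frac{1+o(1)}{D}\int_{\Sym{n}}p(T)\,dT
  \qquad\text{and}\qquad
  \sum_{T\in\Lc\setminus\Sc_N}p(T)=o(1)\sum_{T\in\Lc}p(T).
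\]
\end{theorem}

\begin{proof}
Let $f$ be the probability density proportional to $\sqrt p$. We use the
characters $T\mapsto e^{\pi\ii\tr(XT)}$, for which $\Ec$ is the annihilator
of $\Lc$. By~\eqref{eq:wishart}, the Fourier transforms of $f$ and $f^2$
are
\[
  \psi_0(X)^N\qquad\text{and}\qquad
  \det(I-\ii X/2)^{-(N-(n+1)/2)}\int f^2.
\]
Plancherel's formula gives $\int f^2=2^{-n}J_n$. Both $f$ and $f^2$ are
continuous and decay exponentially. So Poisson summation applies whenever
the dual series converges absolutely, which Lemma~\ref{lem:alias} ensures
in both uses below.

Let $q$ be the restriction of $Df$ to $\Lc$, and let
$\widehat q(X)\coloneqq\sum_{T\in\Lc}q(T)e^{\pi\ii\tr(XT)}$. We have
$\Delta(E/2)\ge\max\{1,2^{-\rank E}\Delta(E)\}$ and $N-(n+1)/2\ge N/2$.
Hence Poisson summation for $f^2$ and Lemma~\ref{lem:alias}(ii) give
\begin{equation}
\label{eq:q2}
  \int_\T|\widehat q|^2d\mu=\sum_{T\in\Lc}q(T)^2
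  =(1+o(1))\,D\int f^2=(1+o(1))\,\mathfrak m.
\end{equation}
This proves the first assertion.

For $X\in\Uc$, parts (ii) and (iii) of Lemma~\ref{lem:alias} give
\begin{equation}
\label{eq:qhat}
  \widehat q(X)=\sum_{E\in\Ec}\psi_0(X+E)^N=(1+o(1))\,\psi_0(X)^N.
\end{equation}
The set $\Uc$ injects into $\T$ by Lemma~\ref{lem:alias}(i), and
$\int_\Uc|\psi_0|^{2N}d\mu=(1-o(1))\mathfrak m$ by
Lemma~\ref{lem:integrals}(iii). So~\eqref{eq:q2} and~\eqref{eq:qhat} imply
\begin{equation}
\label{eq:qtail}
  \int_{\T\setminus\Uc}|\widehat q|^2d\mu=o(\mathfrak m).
\end{equation}

For $T\in\Lc$, put
\[
  P(T)\coloneqq(\det\Lambda)^Ne^{-\pi\tr T}\cdot
  \#\Bigl\{(v_1,\dots,v_N)\in\Lambda^N:\sum_iv_iv_i^{\tp}=T\Bigr\}.
\]
Its Fourier series is $\psi^N$. By Lemma~\ref{lem:major},
$\psi^N=(1+o(1))\psi_0^N$ on $\Uc$, since $Ne^{-\sigma^2}=o(1)$. Combining
this with \eqref{eq:qhat}, \eqref{eq:qtail}, and Corollary~\ref{cor:minor},
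we get
\[
  \sum_{T\in\Lc}(P(T)-q(T))^2=\int_\T|\psi^N-\widehat q|^2d\mu
  =o(\mathfrak m).
\]
As $P$ vanishes outside $\Sc_N$ and $q^2$ is proportional to $p$, the
second assertion follows from~\eqref{eq:q2}.
\end{proof}

\section{Symmetric Weights and Integrality of the Scaled Identity}
\label{sec:symm}

We now prove Theorem~\ref{thm:unimodular}. Set
\[
  k\coloneqq\lceil\log n\rceil,\qquad
  y_i\coloneqq256(1+\log k)\,i\quad(1\le i\le k),\qquad
  \eps\coloneqq\frac1{4y_k},\qquad
  a\coloneqq\lceil ny_k^3\rceil,\qquad N\coloneqq a+n+1.
\]
Then $N=O(n(\log n)^3(\log\log n)^3)$, condition~\eqref{eq:N} holds, and
\begin{equation}
\label{eq:params}
  \eps\to0,\qquad n/a=O(\eps^3),\qquad a\eps^2/n\to\infty.
\end{equation}
Let $L\subseteq\R^n$ be unimodular of rank $n$, and let $s\ge8a\kappa^2$ be
an integer. Since $\kappa^2=O((\log n)^8)$, it suffices to prove that
$sI\in\Sc_{2N}(L)$.

If the columns of $C$ form a basis of $L$, then $(C^{\tp}C)^{-1}$ has
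integer entries, so $I=C(C^{\tp}C)^{-1}C^{\tp}\in\Lc(L)$. We use
coordinates centered at $\frac s2I$:
\[
  \Zc\coloneqq\{Z\in\Sym{n}:\tfrac s2(I+Z)\in\Lc(L)\},\qquad
  \Bc\coloneqq\{Z\in\Zc:\tfrac s2(I+Z)\notin\Sc_N(L)\},
\]
and $\Omega\coloneqq\{Z\in\Zc:\|Z\|\le\eps\}$. The set $\Omega$ is finite,
and $\Omega=-\Omega$ because $sI\in\Lc(L)$. Our aim is to find
$Z\in\Omega$ such that neither $Z$ nor $-Z$ lies in $\Bc$.

We shall twice use a fixed $\frac14$-net of the unit sphere of $\R^n$ with
at most $9^n$ points. Every $A\in\Sym{n}$ satisfies
$\|A\|\le2\max_u|u^{\tp}Au|$, where $u$ ranges over the net.

\subsection{Tilted Wishart Weights}

For $\Theta\in\Sym{n}$ and $Z\in\Zc$, define
\[
  w_\Theta(Z)\coloneqq\bigl({\det}_+(I+Z)\bigr)^a
  e^{-a\tr Z+\tr(\Theta Z)}.
\]
The weight of a subset of $\Zc$ is the sum of the weights of its elements.

\begin{proposition}
\label{prop:tilt}
If $\|\Theta\|\le a\eps/4$, then $w_\Theta(\Omega)>0$ and
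$w_\Theta(\Bc)=o(1)\,w_\Theta(\Omega)$.
\end{proposition}

\begin{proof}
Suppose at first only that $\|\Theta\|\le a/2$. Put
\[
  B\coloneqq\Bigl(\frac{aI-\Theta}{\pi s}\Bigr)^{1/2},\qquad
  \Lambda\coloneqq BL,\qquad
  \sigma\coloneqq\Bigl(\frac{2\pi s}{3a}\Bigr)^{1/2}\ge4\kappa.
\]
The eigenvalues of $B^{-1}$ lie in $[\sigma,\sqrt3\sigma]$, and
$\Lambda^*=B^{-1}L$. Since $L$ is $1$-sparse and $\det L=1$,
condition~\eqref{eq:hyp} holds. The map $Z\mapsto T=\frac s2B(I+Z)B$ takes
$\Zc$ onto $\Lc(\Lambda)$ and $\Bc$ onto
$\Lc(\Lambda)\setminus\Sc_N(\Lambda)$. Moreover,
\[
  p(T)=(s/2)^{na}(\det B)^{2a}e^{-\tr(aI-\Theta)}\,w_\Theta(Z),\qquad
  D=(\det B)^{n+1}.
\]
Put $a'\coloneqq a+(n+1)/2$. Theorem~\ref{thm:almost} now gives
\begin{equation}
\label{eq:partition}
  w_\Theta(\Bc)=o(1)\,w_\Theta(\Zc),\qquad
  w_\Theta(\Zc)=(1+o(1))\,c\,e^{-\tr\Theta}\det(aI-\Theta)^{-a'},
\end{equation}
where $c>0$ does not depend on $\Theta$.

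Now let $\|\Theta\|\le a\eps/4$, and draw $Z\in\Zc$ with probability
proportional to $w_\Theta$. It remains to show that $Z\in\Omega$ with
probability $1-o(1)$. Let $u$ be a unit vector. Put
$\xi\coloneqq\pm a\eps/20$ and
$\beta\coloneqq a\,u^{\tp}(aI-\Theta)^{-1}u$, so that
$|\beta-1|\le\eps/3$. Applying~\eqref{eq:partition} to $\Theta$ and to
$\Theta+\xi uu^{\tp}$ gives
\[
  \Ex\,e^{\xi u^{\tp}Zu}=(1+o(1))\,e^{-\xi}(1-\xi\beta/a)^{-a'}.
\]
For $|x|\le1/2$ we have $-\log(1-x)\le x+x^2$. Hence,
by~\eqref{eq:params},
\[
  -\xi-a'\log(1-\xi\beta/a)
  \le|\xi|\eps\bigl(\tfrac13+\tfrac1{20}+o(1)\bigr)\le0.4\,|\xi|\eps.
\]
Markov's inequality shows that $|u^{\tp}Zu|>\eps/2$ has probability at most
$3e^{-a\eps^2/200}$. By the net, $\|Z\|>\eps$ has probability at most
$3\cdot9^ne^{-a\eps^2/200}=o(1)$.
\end{proof}

\subsection{Cancelling the Skew}

On $\Omega$ we have $w_0(Z)=\exp\tr\bigl(a(\log(I+Z)-Z)\bigr)$, where a
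scalar function acts on a symmetric matrix through its eigenvalues. The
asymmetry of $w_0$ comes from the odd part of $\log(1+z)-z$. We choose a
random $\Theta$ whose cumulants cancel the first $k$ terms of this odd
part. The coefficients are those of Richardson extrapolation.

\begin{proposition}
\label{prop:mix}
There is a random $\Theta\in\Sym{n}$ with $\|\Theta\|\le a\eps/4$ such that
the averaged weight $\bar w(Z)\coloneqq\Ex\,w_\Theta(Z)$ satisfies
$\bar w(-Z)=(1+o(1))\,\bar w(Z)$ for all $Z\in\Omega$.
\end{proposition}

\begin{proof}
Put $\gamma_i\coloneqq\prod_{l\ne i}(1-y_l^2)/(y_i^2-y_l^2)$, where $l$
ranges over $1,\dots,k$. By Lagrange interpolation,
\begin{equation}
\label{eq:lagrange}
  \sum_{i=1}^k\gamma_iy_i^{2j}=1\qquad(0\le j<k).
\end{equation}
Also
\[
  |\gamma_i|\le\prod_{l\ne i}\frac{l^2}{|l^2-i^2|}
  =\frac{2\,(k!)^2}{(k-i)!\,(k+i)!}\le2.
\]
Hence the numbers $b_i^\pm\coloneqq a(2\pm\gamma_i/2)/y_i^3$ are at least
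$n$. Let $H_i^\pm$ be independent Wishart matrices of shapes $b_i^\pm$, and
put
\[
  \Theta_0\coloneqq\sum_{i=1}^k
  y_i\bigl((b_i^+I-H_i^+)+(H_i^--b_i^-I)\bigr).
\]
By~\eqref{eq:wishart}, for $\|Z\|\le2\eps$ we have
$\Ex\,e^{\tr(\Theta_0Z)}=e^{\tr g(Z)}$, where
\[
  g(z)\coloneqq-\sum_{i=1}^k\Bigl(b_i^+\bigl(\log(1+y_iz)-y_iz\bigr)
  +b_i^-\bigl(\log(1-y_iz)+y_iz\bigr)\Bigr).
\]
So on $\Omega$ we have $\Ex\,w_{\Theta_0}(Z)=e^{\tr G(Z)}$, with
$G(z)\coloneqq a(\log(1+z)-z)+g(z)$.

Since $b_i^+-b_i^-=a\gamma_i/y_i^3$, expanding the logarithms gives
\[
  G(z)-G(-z)=2a\sum_{j\ge0}\frac{z^{2j+3}}{2j+3}
  \Bigl(1-\sum_{i=1}^k\gamma_iy_i^{2j}\Bigr).
\]
The terms with $j<k$ vanish by~\eqref{eq:lagrange}. For $|z|\le\eps$, the
remaining terms add up to $O(ak16^{-k})$. As $16^{-k}\le n^{-2.7}$, we have
$nak16^{-k}=o(1)$, and thus
\begin{equation}
\label{eq:even}
  \tr G(-Z)=\tr G(Z)+o(1)\qquad(Z\in\Omega).
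\end{equation}

It remains to truncate $\Theta_0$. For $|z|\le2\eps$ we have
$|y_iz|\le1/2$, so
\begin{equation}
\label{eq:gprime}
  |g'(z)|\le4\eps\sum_{i=1}^k(b_i^++b_i^-)y_i^2
  =16a\eps\sum_{i=1}^k\frac1{y_i}\le\frac{a\eps}{16}.
\end{equation}
Fix $Z$ with $\|Z\|\le\eps$. Let $\Ex_Z$ denote expectation after
reweighting the law of $\Theta_0$ by the density
$e^{\tr(\Theta_0Z)-\tr g(Z)}$. For a unit vector $u$, the derivative of
$x\mapsto\tr g(Z+xuu^{\tp})$ is $u^{\tp}g'(Z+xuu^{\tp})u$.
So~\eqref{eq:gprime} gives
\[
  \Ex_Z\,e^{\pm\eps u^{\tp}\Theta_0u}
  =e^{\tr g(Z\pm\eps uu^{\tp})-\tr g(Z)}\le e^{a\eps^2/16}.
\]
Under the reweighted law, $|u^{\tp}\Theta_0u|>a\eps/8$ therefore has
probability at most $2e^{-a\eps^2/16}$. By the net, the event
$\mathcal A\coloneqq\{\|\Theta_0\|\le a\eps/4\}$ fails with probability at
most $2\cdot9^ne^{-a\eps^2/16}=o(1)$. Taking $Z=0$ shows that
$\Pr(\mathcal A)=1-o(1)$. Taking $Z\in\Omega$ shows that
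\[
  \Ex\bigl[w_{\Theta_0}(Z)\mathbf 1_{\mathcal A}\bigr]
  =(1-o(1))\,e^{\tr G(Z)}.
\]
Let $\Theta$ be $\Theta_0$ conditioned on $\mathcal A$. Then
$\bar w(Z)=(1+o(1))e^{\tr G(Z)}$ on $\Omega$, and~\eqref{eq:even} finishes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unimodular}]
Average Proposition~\ref{prop:tilt} over the random matrix $\Theta$ of
Proposition~\ref{prop:mix}. This gives $0<\bar w(\Omega)<\infty$ and
$\bar w(\Omega\cap\Bc)=o(1)\,\bar w(\Omega)$. Since $\Omega=-\Omega$,
Proposition~\ref{prop:mix} also gives
$\bar w(\Omega\cap(-\Bc))=o(1)\,\bar w(\Omega)$. So, for large $n$, some
$Z\in\Omega$ lies in neither $\Bc$ nor $-\Bc$. Then
\[
  sI=\tfrac s2(I+Z)+\tfrac s2(I-Z)\in\Sc_N(L)+\Sc_N(L)=\Sc_{2N}(L).
  \qedhere
\]
\end{proof}

\section{Conclusion and Future Directions}
\label{sec:conclusion}

Theorem~\ref{thm:main} shows that, for positive semidefinite matrices of
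order $n$, integrality of the entries implies additive integrality at every
scale beyond $n^{1+o(1)}$. By Theorem~\ref{thm:known}, the exponent $1$
cannot be lowered. This determines the growth exponent of the function of
Conway and Sloane (Corollary~\ref{cor:main}).

Our logarithmic factors have two main sources: the constant $\kappa$ in
Proposition~\ref{prop:pointwise}, and the order $k$ of the cancellation in
Proposition~\ref{prop:mix}.

\begin{problem}
Is $\varphi(s)\ge cs$ for some absolute constant $c>0$?
\end{problem}

The proof gives no efficient way of finding a decomposition. Note that a
decomposition of $sI$ over a unimodular lattice exhibits $n$ independent
lattice vectors of length at most $\sqrt s$.

\begin{problem}
For which scales $s=s(n)$ can a decomposition of $sS$ be computed in
polynomial time?
\end{problem}

Finally, a nonsingular matrix needs at least $n$ rank-one summands, so the
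number of summands in Theorem~\ref{thm:main} is also optimal up to a
polylogarithmic factor.

\begin{problem}
Do $O(n)$ summands suffice at scale $n(\log n)^{O(1)}$?
\end{problem}

\appendix

\section{Estimates for Matrix Cauchy Integrals}
\label{sec:integrals}

We prove Lemma~\ref{lem:integrals}. By Weyl's integration formula, the
image of $dX$ on $\Sym{l}$ under the passage to unordered eigenvalues is
\[
  c_l\prod_{i<j}|x_i-x_j|\,dx_1\cdots dx_l,\qquad
  c_l=\frac{\pi^{l(l+1)/4}}{l!\,\prod_{j=1}^l\Gamma(j/2)}\le e^{O(l^2)},
\]
where $\Gamma$ is Euler's function.

\begin{proof}[Proof of Lemma~\ref{lem:integrals}]
For (i), use $|x_i-x_j|\le(1+x_i^2)^{1/2}(1+x_j^2)^{1/2}$. The integral is
then at most
\[
  c_l\Bigl(\int_\R(1+x^2)^{(l-1-2n)/2}dx\Bigr)^l\le c_l\pi^l.
\]

For (ii), write $X\in\Sym{l}$ in terms of its leading block
$X_1\in\Sym{l-1}$, its last diagonal entry $x$, and the rest $y$ of its
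last column. If $x$ and all entries of $y$ lie in $[-1/N,1/N]$, then
\[
  \Delta(X)=\Delta(X_1)\,\bigl|1-\ii x+y^{\tp}(I-\ii X_1)^{-1}y\bigr|
  \le(1+2/N)\,\Delta(X_1).
\]
Hence $J_l\ge e^{-2}(2/N)^lJ_{l-1}\ge N^{-n}J_{l-1}$.

For (iii), draw $X$ with density $\Delta^{-N}/J_n$ and condition on the
eigenvalues $x_2,\dots,x_n$. The density of $x_1$ is proportional to
\[
  F(x)\coloneqq(1+x^2)^{-N/2}\prod_{j=2}^n\frac{|x-x_j|}{\max\{1,|x_j|\}}.
\]
For $|x|>1$, each factor in the product is at most $2|x|$, so
$\int_{|x|>1}F\le2^{-N/2}e^{O(n)}$. The mean over $[-1/N,1/N]$ of the
logarithm of each factor is at least $-\log(eN)$. On that interval
$(1+x^2)^{-N/2}\ge1/2$, so Jensen's inequality gives
$\int_\R F\ge(eN)^{-n}$. A union bound over the eigenvalues shows that
$\|X\|>1$ has probability at most $n^{O(n)}2^{-N/2}\le(3/4)^N$.
\end{proof}

\end{document}
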